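\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\title{The minimum degree of color-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph is $k$-critical if its chromatic number is $k$ and all its proper subgraphs are $(k-1)$-colorable. Let $f_k(n)$ be the largest minimum degree of a $k$-critical graph on $n$ vertices. Dirac's construction from 1952 shows that $f_k(n)$ can be linear in $n$ when $k\geq 6$, and Erd\H{o}s asked whether this is possible for $k=4$ and $k=5$. In 1972, Simonovits and Toft obtained minimum degree of order $n^{1/3}$. We settle both cases by proving that
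\[
f_4(n)=\Theta\left(\frac{n}{\log n}\right)
\qquad\text{and}\qquad
f_5(n)=\Theta(n).
\]
The upper bound comes from a general theorem: for $r\geq 3$, every $n$-vertex graph with chromatic number greater than $r$ and minimum degree at least $(\frac{r-3}{r-2}+\eps)n$ has a subgraph with chromatic number greater than $r$ and only $2^{O(1/\eps)}n$ edges. Both the exponent $O(1/\eps)$ and the density $\frac{r-3}{r-2}$, which is the bounded-VC chromatic threshold of $K_r$, are best possible.
\end{abstract}

\section{Introduction}

How can a graph of large minimum degree fail to be colorable with few colors? For graphs with a forbidden subgraph $H$, this question goes back to Erd\H{o}s and Simonovits~\cite{ES}. It led to the \emph{chromatic threshold} of $H$, the minimum-degree density above which $H$-free graphs have bounded chromatic number, which Allen, B\"ottcher, Griffiths, Kohayakawa, and Morris~\cite{ABGKM} determined for every $H$. Liu, Shangguan, Skokan, and Xu~\cite{LSSX} proposed the variant for host graphs of bounded VC-dimension, and Kim, Liu, Shangguan, Wang, Wu, and Xue~\cite{Kim} showed that its value for $K_r$ is $\frac{r-3}{r-2}$. Recently Hu, Liu, Zhang, and Hong~\cite{HLZH}, and independently Gishboliner, Huang, and Liu~\cite{GHL}, proved that for every $r$-chromatic $H$ with $r\geq3$ the value is either $\frac{r-3}{r-2}$ or $\frac{r-2}{r-1}$. We refer to~\cite{HL} for a survey.

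In the standard lower-bound constructions of this theory, a sparse subgraph is responsible for the chromatic number, and the remaining edges serve only to raise the degrees. Whether such a separation is unavoidable is an older problem. A graph is \emph{$k$-critical} if it has chromatic number $k$ and each of its proper subgraphs is $(k-1)$-colorable, so that every edge is needed. For $k\geq4$ and $n\geq k+2$, let
\[
f_k(n):=\max\{\delta(G): G\text{ is a $k$-critical graph on $n$ vertices}\}.
\]
Dirac~\cite{Dirac} observed that the join of two odd cycles of equal length is $6$-critical and has minimum degree greater than $n/2$. Adding universal vertices gives linear minimum degree for every $k\geq 6$. Erd\H{o}s asked whether $4$-critical graphs can have linear minimum degree, and the same question was posed for $5$-critical graphs; see~\cite{Erdos} and~\cite[Chapter~5]{JT}.

Toft~\cite{Toft70} constructed $4$-critical graphs with about $n^2/16$ edges, but half of their vertices have degree three. Simonovits~\cite{Sim} and Toft~\cite{Toft72} independently found $4$-critical graphs with minimum degree of order $n^{1/3}$. In the other direction, the edge bound of Stiebitz~\cite{Stiebitz} gives $f_k(n)\leq\frac{k-3}{k-2}n$ for large $n$. Luo, Ma, and Yang~\cite{LMY} improved this bound, and their result gives $f_4(n)<0.328n$ for large $n$. To our knowledge, no construction of larger order than $n^{1/3}$ and no sublinear upper bound were known for $k=4$ or $k=5$.

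Our main result answers the question of Erd\H{o}s in the negative and gives the exact order of growth.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $n$,
\[
c\,\frac{n}{\log n}\leq f_4(n)\leq(12+o(1))\frac{n}{\log n}.
\]
\end{theorem}

With one more color the answer changes.

\begin{theorem}\label{thm:five}
For every fixed $k\geq5$ and all sufficiently large $n$,
\[
\frac n8-8\leq f_k(n)\leq\frac{k-4}{k-3}\,n+O\left(\frac{n}{\log n}\right).
\]
\end{theorem}

Thus the order of magnitude of $f_k(n)$ is determined for every $k\geq4$, and it is linear exactly when $k\geq5$. We do not determine the leading constants. The lower bound in Theorem~\ref{thm:five} is of interest for $k=5$, while the upper bound improves the coefficient $\frac{k-3}{k-2}$ for every $k$.

Both upper bounds are consequences of the following theorem. It identifies the minimum degree above which the failure of $r$-colorability is always caused by a sparse subgraph. Here $\eps$ may depend on $n$.

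\begin{theorem}\label{thm:sparse}
Let $r\geq3$.
\begin{enumerate}
\item[(i)] Let $\eps>0$, and let $G$ be an $n$-vertex graph with $\chi(G)>r$ and
$\delta(G)\geq\left(\frac{r-3}{r-2}+\eps\right)n$.
Then $G$ has a subgraph $J$ with
\[
\chi(J)>r\qquad\text{and}\qquad e(J)\leq 2r^2(2r-2)^{6/\eps}\,n.
\]
\item[(ii)] For infinitely many $n$ there is an $n$-vertex graph $G$ with $\chi(G)>r$ and
$\delta(G)\geq\left(\frac{r-3}{r-2}+\Omega\bigl(\frac1{\log n}\bigr)\right)n$
in which every subgraph $J$ with $\chi(J)>r$ has $\Omega(n^2/\log n)$ edges.
\end{enumerate}
\end{theorem}

By (ii), the density $\frac{r-3}{r-2}$ in (i) cannot be lowered, and the factor $2^{O(1/\eps)}$ cannot be replaced by $2^{o(1/\eps)}$.

The reappearance of $\frac{r-3}{r-2}$ has a simple explanation. The key step in~\cite{HLZH} shows that above this density, a graph of bounded VC-dimension is covered by the common neighborhoods of a bounded number of copies of $K_{r-2}$. For each $r$-coloring of these cliques, every vertex has at most two colors left, and a problem with two colors per vertex always has an obstruction of linear size. This yields a subgraph with $O(n)$ edges in (i) when the VC-dimension is bounded and $\eps$ is fixed. For arbitrary graphs, Edwards~\cite{Edwards} had used a cover by $O(\log n)$ cliques to decide $r$-colorability in polynomial time above the same density. Such a cover has polynomially many colorings, which is too many to give a useful bound on $e(J)$.

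We avoid covers altogether. We allow a vertex to remain uncovered, and give it the only color that would restrict few of its neighbors. If these choices fail, then at most \emph{two} of them are to blame, and it suffices to branch on those two vertices. So bounded VC-dimension, which changes the chromatic threshold, is not needed for Theorem~\ref{thm:sparse}. The depth of the branching is $O(1/\eps)$, and this is the source of the logarithm in Theorem~\ref{thm:main}. Our $4$-critical graphs match it by means of binary trees of depth about $\log n$.

Section~\ref{sec:prelim} contains two elementary lemmas. In Section~\ref{sec:upper} we prove the branching lemma and deduce the upper bounds. Section~\ref{sec:lower} gives the constructions for $k=4$ and $k=5$ and completes the proofs.

All graphs are finite and simple, and logarithms have base two. We write $N(v)$ for the neighborhood of $v$, $e(G)$ for the number of edges of $G$, and $[r]$ for $\{1,\ldots,r\}$. The \emph{join} of disjoint graphs is obtained by adding all edges between them.

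\section{Preliminaries}\label{sec:prelim}

\subsection{Essential edges}

Let $G$ be a graph that is not $r$-colorable. An edge $e$ is \emph{essential} if $G-e$ is $r$-colorable; the value of $r$ will always be clear. The next observation means that our constructions need not be critical themselves.

\begin{lemma}\label{lem:essential}
Suppose that $G$ is not $r$-colorable and that every vertex is incident with at least $D\geq1$ essential edges. Then $G$ has a spanning $(r+1)$-critical subgraph with minimum degree at least $D$.
\end{lemma}

\begin{proof}
A minimal subgraph $G'$ that is not $r$-colorable is $(r+1)$-critical. It contains every essential edge $e$, since otherwise $G'\subseteq G-e$.
\end{proof}

\subsection{Lists of size at most two}

Given a list $M(v)$ of colors for each vertex $v$, an \emph{$M$-coloring} is a proper coloring in which every vertex receives a color from its list. The following lemma uses the classical propagation argument for $2$-satisfiability~\cite{EIS}. What matters to us is the bound on the number of one-element lists.

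\begin{lemma}\label{lem:two}
Let $G$ be a graph with at most $n$ vertices, and suppose that $|M(v)|\in\{1,2\}$ for all $v$. If $G$ has no $M$-coloring, then some subgraph $J\subseteq G$ has no $M$-coloring, has at most $2n$ edges, and contains at most two vertices $v$ with $|M(v)|=1$.
\end{lemma}

\begin{proof}
Passing to an induced subgraph, we may assume that every proper induced subgraph of $G$ has an $M$-coloring. Let $V_1$ be the set of vertices with one-element lists.

Let $S\supseteq V_1$ be a nonempty set whose vertices have been given colors from their lists, not necessarily properly. As long as some uncolored vertex $v$ has a colored neighbor $u$ whose color lies in $M(v)$, give $v$ the other color of $M(v)$ and record the edge $uv$. When this process stops, no uncolored vertex has a neighbor whose color lies in its list. The uncolored vertices induce a proper subgraph, which has an $M$-coloring. Since $G$ has none, some edge $xy$ between colored vertices is monochromatic.

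Consider the union of $xy$ and the two paths of recorded edges that lead from $x$ and $y$ back to $S$. It has at most $n$ edges and at most two vertices in $S$. Every color along the two paths was forced, so this graph has no $M$-coloring that agrees with the given colors on $S$.

If $V_1\neq\emptyset$, we apply this with $S=V_1$. Otherwise we fix a vertex $v$, apply it with $S=\{v\}$ once for each color in $M(v)$, and take the union of the two graphs obtained.
\end{proof}

\section{The upper bound}\label{sec:upper}

In the next two subsections, $r\geq3$ and $G$ is an $n$-vertex graph with
\[
\chi(G)>r\qquad\text{and}\qquad\delta(G)\geq\left(\frac{r-3}{r-2}+\eps\right)n.
\]
Put $\gamma:=(r-2)\eps/2$. Each vertex is nonadjacent to at most $(\frac1{r-2}-\eps)n$ vertices, counting itself. Hence
\begin{equation}\label{eq:common}
\text{any set of at most $r-2$ vertices has at least $2\gamma n$ common neighbors.}
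\end{equation}

\subsection{A branching lemma}

A \emph{state} is a map $\psi:S\to[r]$ with $S\subseteq V(G)$. For a color $c\in[r]$, let
\[
A_c(\psi):=\{u\in V(G): u\text{ has no neighbor in }\psi^{-1}(c)\}.
\]
A pair $(v,c)\in V(G)\times[r]$ is \emph{heavy} for $\psi$ if $|N(v)\cap A_c(\psi)|\geq\gamma n$. Otherwise we say that $c$ is \emph{light} at $v$. Note that if $v\in S$, then $\psi(v)$ is light at $v$.

\begin{lemma}\label{lem:branch}
For every state $\psi$ there are a spanning subgraph $J_\psi\subseteq G$ with at most $r^2n$ edges and a set $B_\psi$ of at most $2r-2$ heavy pairs with the following property. Every proper $r$-coloring $\varphi$ of $J_\psi$ that extends $\psi$ satisfies $\varphi(v)=c$ for some $(v,c)\in B_\psi$.
\end{lemma}

\begin{proof}
If no color is light at some vertex $v$, let $J_\psi$ have no edges and put $B_\psi:=\{v\}\times[r]$. So assume that every vertex has a light color. Let $M(v)$ consist of the light color at $v$ if there is exactly one, and of any two light colors at $v$ otherwise. We put three groups of edges into $J_\psi$.

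First, for every color $c$ and every vertex $u\notin A_c(\psi)$, take one edge from $u$ to $\psi^{-1}(c)$. These are at most $rn$ edges.

Second, consider a vertex $v$ with $M(v)=\{c,c'\}$, where $c\neq c'$. Fewer than $2\gamma n$ neighbors of $v$ lie in $A_c(\psi)\cup A_{c'}(\psi)$. By~\eqref{eq:common}, we can choose one at a time vertices $u_1,\ldots,u_{r-2}$ outside $A_c(\psi)\cup A_{c'}(\psi)$ such that $\{v,u_1,\ldots,u_{r-2}\}$ is a clique. Take the edges of this clique. Over all $v$, these are at most $\binom{r-1}{2}n$ edges.

Third, $G$ has no $M$-coloring because $\chi(G)>r$. Take the edges of the subgraph $J$ given by Lemma~\ref{lem:two}, and let $X$ be the set of vertices of $J$ with one-element lists, so that $|X|\leq2$. Altogether,
\[
e(J_\psi)\leq\left(r+\binom{r-1}2+2\right)n\leq r^2n.
\]
Let $B_\psi:=\{(v,c):v\in X,\ c\notin M(v)\}$. These are at most $2r-2$ pairs. They are heavy, since a vertex of $X$ has only one light color.

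Now let $\varphi$ be a proper $r$-coloring of $J_\psi$ extending $\psi$, and let $v$ be a vertex with a two-element list $\{c,c'\}$. By the first group of edges, none of the corresponding vertices $u_1,\ldots,u_{r-2}$ has color $c$ or $c'$. By the second group, they use all the other $r-2$ colors, and hence $\varphi(v)\in M(v)$. Since $J$ has no $M$-coloring, some $v\in X$ has $\varphi(v)\notin M(v)$. Then $(v,\varphi(v))\in B_\psi$.
\end{proof}

\subsection{Sparse subgraphs}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}(i)]
We build a rooted tree of states, starting from the empty state. For each $(v,c)\in B_\psi$ with $v$ outside the domain of $\psi$, the state $\psi$ has a child obtained by giving $v$ the color $c$.

Since $(v,c)$ is heavy, passing to this child removes at least $\gamma n$ vertices from $A_c$, and it leaves the other sets $A_{c'}$ unchanged. Initially $\sum_c|A_c|=rn$. The depth of the tree is therefore at most
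\[
\frac r\gamma=\frac{2r}{(r-2)\eps}\leq\frac6\eps,
\]
and the tree has at most $2(2r-2)^{6/\eps}$ nodes. Let $J$ be the union of the graphs $J_\psi$ over all nodes $\psi$. Then $e(J)\leq2r^2(2r-2)^{6/\eps}n$.

Suppose that $J$ has a proper $r$-coloring $\varphi$, and let $\psi$ be a deepest node that $\varphi$ extends. By Lemma~\ref{lem:branch}, $\varphi(v)=c$ for some $(v,c)\in B_\psi$. The vertex $v$ is outside the domain of $\psi$, as otherwise $\psi(v)=c$ and $c$ would be light at $v$. Hence $\varphi$ extends a child of $\psi$, a contradiction.
\end{proof}

\subsection{Critical graphs}

\begin{proposition}\label{prop:upper}
For every fixed $k\geq4$,
\[
f_k(n)\leq\frac{k-4}{k-3}\,n+\bigl(6\log(2k-4)+o(1)\bigr)\frac n{\log n}.
\]
\end{proposition}

\begin{proof}
Let $G$ be a $k$-critical graph on $n$ vertices, put $r:=k-1$, and write $\delta(G)=(\frac{r-3}{r-2}+\eps)n$. We may assume that $\eps\geq1/\log n$. The only subgraph of $G$ that is not $r$-colorable is $G$ itself, so Theorem~\ref{thm:sparse}(i) gives
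\[
\frac{n^2}{2\log n}\leq e(G)\leq2r^2(2r-2)^{6/\eps}\,n.
\]
Taking logarithms, we obtain $(6/\eps)\log(2r-2)\geq(1-o(1))\log n$, as required.
\end{proof}

\section{The lower bound}\label{sec:lower}

Both constructions develop the principle behind Toft's graph~\cite{Toft70}. Two sparse gadgets each force some vertex to take an exceptional color, and a dense graph between them contains exactly one conflicting edge for each pair of choices. In Toft's graph the gadgets themselves have low degree. We arrange that their vertices also take part in the conflicts. As is usual in coloring reductions, a clique serves as a palette. Tree gadgets that select a leaf were used for a different purpose by Jansen and Pieterse~\cite{JP}.

\subsection{The case \texorpdfstring{$k=4$}{k=4}}

The colors are the elements of $\Z_3$. For distinct colors $d$ and $c$, we write $d*c$ for the third color. Fix an integer $h\geq9$, and put
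\[
L:=h+7\qquad\text{and}\qquad D:=\lfloor2^{h-1}/L\rfloor.
\]
Then $2^{h-2}\leq LD\leq2^{h-1}$ and $D\leq2^{h-5}$. We define a graph $G_h$ in four steps.

\medskip
\noindent\emph{Step 1: the tree.}
Start with the complete binary tree with levels $1,\ldots,h+1$, the root being at level $1$. Extend each vertex $y_0$ at level $h+1$ to a path $y_0y_1\cdots y_6$ using six new vertices. We call this path a \emph{tail}. The resulting tree $T$ has levels $1,\ldots,L$.

Each vertex $x$ has a \emph{base color} $\beta(x)$. The root has base color $0$, and the two children of a vertex $x$ at level at most $h$ receive the two colors other than $\beta(x)$. On a tail with $\beta(y_0)=d$, the base colors, and \emph{second colors} $\alpha(y_j)$, are as follows.
\[
\begin{array}{c|ccccccc}
 & y_0&y_1&y_2&y_3&y_4&y_5&y_6\\ \hline
\beta & d&d+1&d+2&d&d+1&d&d+2\\
\alpha & d+1&d+2&d&d+1&d&d+2&d+1
\end{array}
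\]
Thus $\alpha(y_j)=\beta(y_{j+1})$ for $j\leq5$. Moreover, as $j$ ranges over $1,\ldots,6$, the pair $(\beta(y_j),\alpha(y_j))$ equals each ordered pair of distinct colors exactly once.

A \emph{branch} is a path from the root to the last vertex of a tail. For a vertex $x$ of a branch $R$, its \emph{shifted color} $\alpha_R(x)$ is the base color of the next vertex of $R$; for the last vertex it is $\alpha(y_6)$. We always have $\alpha_R(x)\neq\beta(x)$, and $\alpha_R=\alpha$ on the tail. Giving the vertices of $R$ their shifted colors, and all other vertices their base colors, yields a proper coloring of $T$.

\medskip
\noindent\emph{Step 2: four copies and a palette.}
Take disjoint copies $T_0,T_1,T_2,T_3$ of $T$. Join the root of $T_0$ to that of $T_2$, and the root of $T_1$ to that of $T_3$. Add a triangle $p_0p_1p_2$, and join every tail vertex $y$ to $p_{\beta(y)*\alpha(y)}$.

\medskip
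\noindent\emph{Step 3: types and labels.}
Types are elements of $\Z_8$. The vertices in the two subtrees below the root of $T_i$ have types $i$ and $i+4$, respectively, and the root has both types. The type of a branch is the type of its tail. There are $2^{h-1}$ tails of each type. Give each tail a \emph{label} $(\ell,s)\in[L]\times[D]$ so that, within each type, every label is used and every label with $\ell=1$ is used exactly once. A branch has the label of its tail.

Every color is the base color of one of the four grandchildren of any vertex at level $h-2$ or $h-1$. Hence, for every type and every color $d$,
\begin{equation}\label{eq:many}
\begin{gathered}
\text{each of the levels $h$ and $h+1$ contains at least $2^{h-4}\geq2D$}\\
\text{vertices of that type with base color $d$.}
\end{gathered}
\end{equation}

\noindent\emph{Step 4: test vertices.}
For each $a\in\Z_8$, add a set $Z_a$ of \emph{test vertices} $z(a,\ell,s,d,c)$, where $(\ell,s)\in[L]\times[D]$ and $d,c$ are distinct colors. Join $z(a,\ell,s,d,c)$ to
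\begin{enumerate}
\item[(E1)] the vertex $p_d$;
\item[(E2)] in every tail of type $a$ and label $(\ell,s)$, the unique vertex $y_j$ with $1\leq j\leq6$, $\beta(y_j)=d$, and $\alpha(y_j)=d*c$;
\item[(E3)] every vertex of type $a-1$ at level $\ell$ with base color $d$;
\item[(E4)] every vertex of type $a-3$ at level $h$ with base color $d$.
\end{enumerate}
This completes the definition of $G_h$. The test vertices form an independent set, and all tree neighbors of $z(a,\ell,s,d,c)$ have base color $d$.

Let $R$ be a branch of type $a$ and label $(\ell,s)$, and let $R'$ be a branch of type $a-1$ or $a-3$. Let $x$ be the vertex of $R'$ at level $\ell$ in the first case, and at level $h$ in the second. The \emph{conflict edge} of $(R,R')$ is
\[
xz,\qquad\text{where }z:=z\bigl(a,\ell,s,\beta(x),\alpha_{R'}(x)\bigr).
\]
It is an edge of $G_h$ by (E3) or (E4).

\begin{lemma}\label{lem:not3}
The graph $G_h$ is not $3$-colorable.
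\end{lemma}

\begin{proof}
Suppose that $\varphi$ is a proper $3$-coloring. We may assume that $\varphi(p_i)=i$ for all $i$. Let $x$ be a tree vertex with $\varphi(x)\neq\beta(x)$. If $x$ lies in a tail, then its edge to the palette forces $\varphi(x)=\alpha(x)$. Hence, unless $x$ is at level $L$, it has a child $x'$ with $\beta(x')=\varphi(x)$, and then $\varphi(x')\neq\beta(x')$. It follows that if a root does not have color $0$, then its tree contains a branch on which $\varphi$ agrees with the shifted colors.

The two edges between roots now give one such branch in $T_0\cup T_2$ and one in $T_1\cup T_3$. Their types have different parity, so they differ by $\pm1$ or $\pm3$. We may therefore name them $R$ and $R'$ so that $R$ has type $a$ and $R'$ has type $a-1$ or $a-3$. Let $xz$ be the conflict edge of $(R,R')$, and put $d:=\beta(x)$ and $c:=\varphi(x)$. Then $z$ is adjacent to $p_d$, which has color $d$, to $x$, which has color $c$, and by (E2) to a vertex of $R$ with color $d*c$. No color is left for $z$.
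\end{proof}

\begin{lemma}\label{lem:conflict}
Let $R$ be a branch of type $a$. Let $R'$ be a branch of type $a-1$, or a branch of type $a-3$ whose label $(\ell',s')$ has $\ell'\neq1$. Then every test vertex has at most one neighbor on each of $R$ and $R'$, and every test vertex with neighbors on both lies in $Z_a$. Moreover, the conflict edge of $(R,R')$ is essential.
\end{lemma}

\begin{proof}
A branch of type $b$ sends edges to test vertices in just four ways: to $Z_b$ by (E2), to $Z_{b+1}$ by (E3), to $Z_{b+3}$ by (E4), and to $Z_{b+5}$ by (E3) applied to its root, which also has type $b+4$. In the last case only test vertices with second coordinate $1$ are reached. In each case a test vertex has at most one neighbor on the branch. The sets $Z_{a+j}$ that can be reached are given by
\[
\begin{array}{ll}
j\in\{0,1,3,5\}&\text{for }R,\\
j\in\{7,0,2,4\}&\text{for $R'$ of type }a-1,\\
j\in\{5,6,0,2\}&\text{for $R'$ of type }a-3.
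\end{array}
\]
Apart from $j=0$, the only value shared by $R$ and $R'$ is $j=5$, when $R'$ has type $a-3$. In $Z_{a+5}$, the neighbors of $R$ have second coordinate $1$, and those of $R'$ have second coordinate $\ell'\neq1$. This proves the first assertion.

Let $xz$ be the conflict edge, where $z=z(a,\ell,s,d,c)$. Give $p_i$ color $i$, give the vertices of $R\cup R'$ their shifted colors, and give all other tree vertices their base colors. One of the two branches lies in $T_0\cup T_2$ and the other in $T_1\cup T_3$, so this is a proper coloring of the graph obtained in Step~2.

All neighbors of a test vertex outside $R\cup R'$ have the same color. Thus the coloring extends to every test vertex, except possibly those with neighbors on both $R$ and $R'$. Such a vertex lies in $Z_a$. Since it has a neighbor on $R$, its first three coordinates are $(a,\ell,s)$, and so its neighbor on $R'$ is $x$. It is therefore either $z$ or $z':=z(a,\ell,s,d,d*c)$.

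The neighbor of $z'$ on $R$ has color $d*(d*c)=c$, which is also the color of $x$. So $z'$ can receive color $d*c$. The only neighbor of $z$ with color $c$ is $x$, so giving $z$ color $c$ completes a proper coloring of $G_h-xz$.
\end{proof}

\begin{lemma}\label{lem:degrees}
In the graph $G_h$,
\begin{enumerate}
\item[(i)] every tree vertex is incident with at least $D$ essential edges of the form \textup{(E3)};
\item[(ii)] every test vertex is incident with at least $D$ essential edges of the form \textup{(E4)};
\item[(iii)] every palette vertex is joined to tail vertices by at least $D$ essential edges.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x$ be a vertex at level $\ell$, and let $R'$ be a branch through $x$, say of type $a-1$. For each $s\in[D]$, choose a branch $R$ of type $a$ and label $(\ell,s)$. The conflict edges of these $D$ pairs $(R,R')$ are distinct and contain $x$. They are essential by Lemma~\ref{lem:conflict}.

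(ii) Let $z=z(a,\ell,s,d,c)$, and fix a branch $R$ of type $a$ and label $(\ell,s)$. By~\eqref{eq:many}, at least $2D$ vertices $x$ of type $a-3$ at level $h$ have base color $d$. For each of them, let $R'_x$ be the branch through $x$ and through its child of base color $c$. The conflict edge of $(R,R'_x)$ is $xz$. At most $D$ of the branches $R'_x$ have a label with first coordinate $1$, and Lemma~\ref{lem:conflict} applies to all the others.

(iii) Fix a color $g$. By~\eqref{eq:many}, there are at least $D$ tails $y_0\cdots y_6$ with $\beta(y_0)+2=g$, and for each of them $y_0p_g$ is an edge. Let $R$ be the branch containing such a tail, say of type $a$, and let $R'$ be any branch of type $a-1$. Give $p_i$ color $i$. Use the shifted colors on $R'$ and on the first $h$ vertices of $R$, give $y_0$ color $g$, and use base colors on all other tree vertices.

The parent of $y_0$ has color $g-2$, and $y_1$ has color $g-1$. So $y_0p_g$ is the only monochromatic edge so far. By Lemma~\ref{lem:conflict}, a test vertex with neighbors on both branches lies in $Z_a$. Its neighbor on $R$ is then one of $y_1,\ldots,y_6$, and these have their base colors. Hence every test vertex has at most one tree neighbor that does not have its base color, and so at most two colors appear in its neighborhood. The coloring therefore extends to $G_h-y_0p_g$.
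\end{proof}

\begin{proposition}\label{prop:four}
We have $f_4(n)=\Omega(n/\log n)$.
\end{proposition}

\begin{proof}
Each tree has $8\cdot2^h-1$ vertices, and the number $48LD$ of test vertices lies between $12\cdot2^h$ and $24\cdot2^h$. Therefore
\[
44\cdot2^h-1\leq|V(G_h)|<56\cdot2^h.
\]
Given a large $n$, choose $h$ with $56\cdot2^h\leq n<112\cdot2^h$. Then $n-|V(G_h)|$ is positive and at most six times the number of test vertices. So we can form a graph $G$ on exactly $n$ vertices by replacing each test vertex $z$ with between one and seven copies. Every copy keeps all the edges (E1) and (E2) of $z$. Each edge (E3) or (E4) of $z$ is assigned to exactly one copy, with the essential edges (E4) shared out as evenly as possible.

The proof of Lemma~\ref{lem:not3} shows that $G$ is not $3$-colorable: in its last step, use the copy of $z$ that is adjacent to $x$. Identifying the copies gives a homomorphism from $G$ to $G_h$, under which each edge counted in Lemma~\ref{lem:degrees} has a single preimage. These preimages are therefore essential in $G$. Thus every vertex of $G$ is incident with at least $\lfloor D/7\rfloor$ essential edges, and Lemma~\ref{lem:essential} gives
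\[
f_4(n)\geq\lfloor D/7\rfloor=\Omega(2^h/h)=\Omega(n/\log n).\qedhere
\]
\end{proof}

\subsection{The case \texorpdfstring{$k=5$}{k=5}}

With four colors, odd cycles can take the place of the binary trees, and the logarithm disappears.

\begin{proposition}\label{prop:five}
For all sufficiently large $n$, we have $f_5(n)\geq n/8-8$.
\end{proposition}

\begin{proof}
Write $n=8m+8-q$ with $0\leq q\leq7$, and assume first that $q=0$. Take a clique $\{p_1,p_2,p_3,p_4\}$, two odd cycles $v_0v_1\cdots v_{2m}$ and $w_0w_1\cdots w_{2m}$, and further vertices $x_0,\ldots,x_{2m}$ and $y_0,\ldots,y_{2m}$. For all $i,j\in\{0,\ldots,2m\}$, add the following edges:
\begin{enumerate}
\item[(a)] $v_ip_4$ and $w_jp_3$;
\item[(b)] $x_iv_i,\ x_ip_1,\ x_ip_2$ and $y_jw_j,\ y_jp_1,\ y_jp_2$;
\item[(c)] $v_iy_j$ if $i+j$ is even, and $x_iw_j$ if $i+j$ is odd.
\end{enumerate}
Call this graph $G$. In every coloring below, $p_t$ has color $t$ for $t\in[4]$.

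Suppose that $G$ has a proper $4$-coloring. The first cycle is odd and avoids color $4$, so some $v_i$ has color $3$, and then $x_i$ has color $4$. Similarly, some $w_j$ has color $4$, and then $y_j$ has color $3$. One of the pairs $v_iy_j$ and $x_iw_j$ is an edge, and both are monochromatic. Hence $G$ is not $4$-colorable.

For any $i$ and $j$, define a coloring $\varphi_{ij}$ as follows. Give $v_i$ and $y_j$ color $3$, and give $x_i$ and $w_j$ color $4$. Color the remainder of each cycle properly with $1$ and $2$. Give all other vertices $x_{i'}$ color $3$, and all other vertices $y_{j'}$ color $4$. The only monochromatic edge is the one among $v_iy_j$ and $x_iw_j$ that belongs to $G$. So every edge in (c) is essential, and each vertex outside the palette is incident with at least $m$ such edges.

It remains to treat the palette. Give $v_i$ and $w_0$ color $4$, color the remainder of both cycles properly with $1$ and $2$, and give all vertices $x_{i'}$ and $y_{j'}$ color $3$. Only $v_ip_4$ is monochromatic, so this edge is essential. Likewise, give $v_0$ and $w_j$ color $3$, color the remainder of both cycles properly with $1$ and $2$, and give all vertices $x_{i'}$ and $y_{j'}$ color $4$. This shows that $w_jp_3$ is essential.

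Finally, let $i$ be odd and let $\{t,t'\}=\{1,2\}$. Choose $\varphi_{i0}$ so that $w_2,w_4,\ldots,w_{2m}$ have color $t'$. Its only monochromatic edge is $x_iw_0$, and the only neighbor of $x_i$ with color $t$ is $p_t$. Recoloring $x_i$ with $t$ shows that $x_ip_t$ is essential. Thus every vertex of $G$ is incident with at least $m$ essential edges.

If $q>0$, identify $y_{4t}$ with $y_{4t+2}$ for $0\leq t<q$. The resulting graph has $n$ vertices and is not $4$-colorable. In each coloring above, give a merged vertex color $3$ if one of its two constituents had color $3$, and color $4$ otherwise. The two constituents have the same neighbors under (c), and the vertices $w_{j'}$ never have color $3$ in a coloring in which the constituents differ. So there is still exactly one monochromatic edge. Every vertex is therefore incident with at least $m-7\geq n/8-8$ essential edges, and Lemma~\ref{lem:essential} applies.
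\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Proposition~\ref{prop:four} with the case $k=4$ of Proposition~\ref{prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
The upper bound follows from Proposition~\ref{prop:upper}. Adding a universal vertex to a $k$-critical graph produces a $(k+1)$-critical graph, so $f_{k+1}(n)\geq f_k(n-1)+1$. The lower bound now follows from Proposition~\ref{prop:five} by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}(ii)]
By Theorem~\ref{thm:main}, for large $m$ there is a $4$-critical graph $F$ on $m$ vertices with minimum degree $D=\Theta(m/\log m)$. Let $G$ be the join of $F$ and $r-3$ independent sets, each of order $m-D$. Then $\chi(G)=r+1$, the order of $G$ is $n=(r-2)(m-D)+D$, and
\[
\delta(G)=n-(m-D)=\frac{r-3}{r-2}\,n+\frac D{r-2}.
\]
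Deleting any edge of $F$ makes $G$ $r$-colorable. Hence every subgraph of $G$ with chromatic number greater than $r$ contains all edges of $F$, and there are at least $mD/2=\Omega(n^2/\log n)$ of them.
\end{proof}

\end{document}
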